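\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,cite}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\mc{\mathcal}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\U{\mathsf U}
\def\Pot{\mathbf S}
\def\Re{\operatorname{Re}}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\hfill$\blacksquare$\medskip}

\title{Extremal metrics and the Calabi flow on unstable toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Delzant polytope of any compact toric K\"ahler manifold, in any dimension, splits canonically into convex cells and a thin set. Each cell is the moment image of a smooth extremal metric on a Zariski open subset of the manifold. As time tends to infinity, the weak Calabi flow subconverges to such metrics over the cells and collapses over the thin set. A decomposition of this kind was predicted by Donaldson. The main tool is a local estimate for the Abreu equation which holds up to the boundary and requires no stability.
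\end{abstract}

\tableofcontents

\section{Introduction}

A K\"ahler metric is extremal if it is a critical point, within its class, of the $L^2$ norm of the scalar curvature. On a toric manifold the invariant metrics correspond to convex functions $u$ on the Delzant polytope $\Delta$, and the extremal ones solve the Abreu equation $\mc S(u)=K$ with $K$ affine (see \cite{Ab,Gu}). Donaldson's program for this equation \cite{D1} has two parts. One is to decide when a solution exists. The other is to find what replaces the solution when there is none.

The first part is now well understood. Donaldson \cite{D3} treated constant scalar curvature on toric surfaces. Chen, Li and Sheng \cite{CLS} solved $\mc S(u)=K$ on toric surfaces for uniformly stable, edge-nonvanishing $K$. After the estimates of Chen and Cheng \cite{CC}, Li, Lian and Sheng \cite{LLS} showed that uniform stability suffices in all dimensions. For general polarized manifolds, existence has been characterized by strengthened forms of $K$-stability (see \cite{BJ,DZ,Tr}), and $K$-polystability itself is not enough \cite{Liu}.

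Much less is known about the second part, although unstable classes occur already on toric surfaces \cite{D1}. In \cite[\S7]{D1} Donaldson proposed that the Calabi flow should break an unstable polygon into pieces. Some of the pieces should carry complete extremal metrics, and over the others the torus orbits should collapse. Sz\'ekelyhidi \cite{Sz2} verified a picture of this type on a ruled surface, where there is only one space variable. For a toric manifold he constructed a concave function $B$ on $\Delta$, the optimal destabilizer, and proved that the scalar curvature along the flow tends to $B$ in $L^2$ if the flow exists for all time \cite{Sz1}; see also \cite{LLS,LSY}. The complete metrics expected on the pieces are studied in \cite{AAS}.

The smooth flow can become singular in finite time, even on $\mathbb{CP}^{10}$ \cite{OA}. In arbitrary dimension one therefore uses the weak Calabi flow of Streets \cite{St}, which exists for all time. When the weak flow diverges, the results of \cite{BDL,Xia} describe its asymptotic direction in the space of potentials. They give no limit for the metrics themselves.

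Here we obtain such limits, with no assumption on the dimension, the stability or the curvature. Roughly, a point of $\Delta$ is \emph{stable} if Donaldson's linear functional controls convex functions near that point. The components of the set of stable points are the \emph{cells}, and the rest of $\Delta$ is the \emph{thin set}. A convex cell $\Omega$ determines a Zariski open toric subvariety $M_\Omega\subset M$. An \emph{admissible solution} on $\Omega$ gives a K\"ahler metric on all of $M_\Omega$, and has boundary measure zero on the new boundary $\p\Omega\cap\Delta$, as a cusp has. The precise definitions are in \S\ref{s_cells} and \S\ref{s_flow}. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $(M,\omega)$ be a compact toric K\"ahler manifold, let $\Delta$ be its Delzant polytope, and let $B$ be the function of Theorem \ref{thm_B}.
\begin{enumerate}
\item[(1)] Every cell $\Omega$ of $(\Delta,B)$ is convex, $B$ is affine on $\Omega$, and $\mc S(u)=B$ has an admissible solution on $\Omega$. Each such solution defines a smooth extremal K\"ahler metric on $M_\Omega$.
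\end{enumerate}
Let $u(t)$ be the weak Calabi flow starting at any invariant K\"ahler metric in $[\omega]$, and let $A_t$ be its scalar curvature.
\begin{enumerate}
\item[(2)] For $t\geq1$, $\ \|A_t-B\|_{L^2}^2\leq\|A_t\|^2_{L^2}-\|B\|^2_{L^2}\leq C/t$.
\item[(3)] Every sequence $t_k\to\infty$ has a subsequence along which, on every cell $\Omega$, $u(t_k)$ converges modulo affine functions to an admissible solution of $\mc S(u)=B$. On compact subsets of $\Omega$ the potentials converge uniformly, the Hessians in total variation, and the inverse Hessians in $L^1$.
\item[(4)] On the thin set, the volume of the torus orbits tends to zero in measure as $t\to\infty$.
\item[(5)] Suppose that the cell $\Omega$ is uniformly stable, or that the thin set has measure zero. Then the limit on $\Omega$ depends neither on the sequence nor on the initial metric. The thin set has measure zero whenever the modified Mabuchi functional $\mc F_B$ is bounded below.
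\end{enumerate}
\end{theorem}

The cells depend only on the K\"ahler class. If the class contains an extremal metric, then $\Delta$ is the only cell. Part (1) is a case of the next theorem, which extends the existence theorems of \cite{CLS,LLS} from uniformly stable to semistable data.

\begin{theorem}\label{thm_semi}
Let $K\in L^\infty(\Delta)$, and suppose that $(\Delta,K)$ is semistable. Then every cell of $(\Delta,K)$ is convex and carries an admissible solution of $\mc S(u)=K$.
\end{theorem}

Both results rest on a compactness theorem whose only hypothesis is a bound on the scalar curvature.

\begin{theorem}\label{thm_cpt}
Let $u_k$ be the symplectic potentials of invariant K\"ahler metrics $\omega_k\in[\omega]$ with $|\mc S(u_k)|\leq K_o$. After passing to a subsequence, $\mc S(u_k)$ converges weak-$*$ to some $K\in L^\infty(\Delta)$, and there are at most countably many disjoint open convex sets $\Omega_i\subset\Delta$ such that:
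\begin{enumerate}
\item[(1)] For each $i$, after pulling back by elements of $(\C^*)^n$, $\omega_k$ converges in $C^1_{loc}(M_{\Omega_i})$ to the metric of an admissible solution of $\mc S(u)=K$ on $\Omega_i$.
\item[(2)] The volume of the torus orbits tends to zero almost everywhere on $\Delta\setminus\bigcup\Omega_i$.
\item[(3)] If $\sup_k\mc L_K(u_k)<\infty$, the $\Omega_i$ are exactly the cells of $(\Delta,K)$.
\end{enumerate}
\end{theorem}

Some features of Donaldson's picture are not addressed. We prove the cusp condition in the integral form \eqref{eq_flux}, and we do not prove geodesic completeness. We make no assertion on the number of cells, which the statements allow to be zero or infinite, or on whether the cells are polytopes. Outside the cases in Theorem \ref{thm_main}(5), we do not prove that the limit is unique.

We comment on the proof. The estimates of \cite{CLS} require a bound on the potential on all of $\Delta$, and those of \cite{CC} require a bound on the entropy. Both bounds fail when the manifold breaks up. Our main new estimate, Proposition \ref{prop_upper}, bounds the volume form on a whole coordinate chart in terms of the potential on one small compact subset of $\Delta$. It comes from testing the equation against a cone whose vertex lies slightly outside the polytope. The integral estimates of Chen and Cheng can then be localized by a barrier, in the manner of Tsuji \cite{Ts}. A second difficulty is that the scalar curvature of the weak flow is only in $L^2$. We use the rate in Theorem \ref{thm_main}(2) to show that the flow is asymptotic to smooth metrics of uniformly bounded scalar curvature. The cells have an analogue in the irreducible convex pavings of martingale transport \cite{DT}, but we use no result of that theory.

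Notation and known results are collected in \S\ref{s_pre}. The local estimate is proved in \S\ref{s_det} and \S\ref{s_reg}, and Theorems \ref{thm_semi} and \ref{thm_cpt} in \S\ref{s_conv}. The flow is studied in \S\ref{s_est}, and Theorem \ref{thm_main} is proved in \S\ref{s_proof}.

\section{K\"ahler geometry on toric manifolds}\label{s_pre}

\subsection{Potentials and coordinate charts}\label{s_chart}

We refer to \cite{Ab,Gu,D1} for this subsection. Write
$$\Delta=\{\xi\in\R^n\mid l_a(\xi)=\langle\xi,\nu_a\rangle-\lambda_a>0\text{ for all }a\},\qquad v=\sum_a l_a\log l_a,$$
where the $\nu_a$ are the primitive inward normals. Let $d\mu$ be Lebesgue measure, $|E|=\mu(E)$ and $V=|\Delta|$. On the facet $\{l_a=0\}$ the measure $d\sigma$ is given by $d\sigma\wedge dl_a=\pm d\mu$. Euclidean balls are denoted by $D_r(p)$.

Let $\Pot$ be the set of symplectic potentials. These are the functions $u$ with $u-v\in C^\infty(\bar\Delta)$ whose restrictions to $\Delta$ and to each open face have positive definite Hessian. Let $f$ be the Legendre transform of $u\in\Pot$. We always relate $\xi\in\Delta$ and $x\in\R^n$ by $x=\nabla u(\xi)$. With $x_i=\log|z_i|^2$, the form $\sqrt{-1}\p\bar\p f$ on $(\C^*)^n$ extends to a K\"ahler metric $\omega_u$ on $M$. Adding an affine function to $u$ moves $\omega_u$ by an element of $(\C^*)^n$. For $u=v$ we write $f_o$ and $\omega_o$; then $f-f_o\in C^\infty(M)$. Put
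$$H_u=(u^{ij})=(\nabla^2u)^{-1}=\nabla^2f,\qquad\rho=\rho_u=\det H_u.$$
Thus $d\mu=\rho\,dx$. The function $\rho$ is continuous on $\bar\Delta$ and vanishes on $\p\Delta$, and $\sqrt\rho$ is a constant multiple of the volume of the torus orbit. The tangent plane of $u$ at $\xi$ is the graph of
$$\ell_\xi(q)=u(\xi)+\langle x,q-\xi\rangle=\langle q,x\rangle-f(x),\qquad q\in\R^n.$$

Let $p\in\bar\Delta$ lie on exactly $m\geq0$ facets. In \emph{coordinates adapted to $p$}, obtained by a translation and an element of $GL(n,\mathbb Z)$, we have $p=0$ and these facets are given by $l_i=\xi_i$, $1\leq i\leq m$. In such coordinates $f$ extends to a smooth potential of $\omega_u$ on the chart $\U_p=\C^m\times(\C^*)^{n-m}\subset M$. The support function
$$h(x)=\max_{\xi\in\bar\Delta}\langle\xi,x\rangle$$
is comparable to $\sum_{i\leq m}x_i^++\sum_{j>m}|x_j|$, so it is an exhaustion function of $\U_p$. For each fixed $u\in\Pot$,
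\begin{equation}\label{eq_asym}
f=h+O(1),\qquad\log\rho\leq x_1+\dots+x_m+C_ph+O(1),
\end{equation}
where $O(1)$ depends on $u$, but $C_p$ depends only on $\Delta$ and $p$. Indeed, $\omega_u^n$ is a smooth volume form. So $\log\rho$ differs by a bounded amount from the function that is linear on each normal cone of $\Delta$ and equals $-1$ at each $-\nu_a$. This function is $x_1+\dots+x_m$ on $\{h=0\}$.

Finally, let $s_a$ be a section defining the $a$-th toric divisor, measured in a smooth Hermitian metric. Then
\begin{equation}\label{eq_PL}
f_o+\sum_al_a(p)\log|s_a|^2\in C^\infty(M).
\end{equation}

\subsection{The Abreu equation and stability}

The scalar curvature of $\omega_u$ is
\begin{equation}\label{eq_abreu}
\mc S(u)=-\sum\frac{\p^2u^{ij}}{\p\xi_i\p\xi_j}
=-\frac1\rho\sum u^{ij}\frac{\p^2\rho}{\p\xi_i\p\xi_j}
=-\sum f^{ij}\frac{\p^2\log\rho}{\p x_i\p x_j}.
\end{equation}

Convex functions on $\Delta$ are extended to $\p\Delta$ by radial limits. Let $\mc C$ be the set of those which are $\sigma$-integrable. For $g\in\mc C$, $D^2g$ denotes the Hessian measure and $\nabla^2g$ the density of its absolutely continuous part. For symmetric matrices we write $H:H'=\operatorname{tr}(HH')$. Donaldson's linear functional is
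$$\mc L_K(g)=\int_{\p\Delta}g\,d\sigma-\int_\Delta Kg\,d\mu.$$
Let $u\in\Pot$. By \cite[\S3.3]{D1},
\begin{equation}\label{eq_ibp}
\mc L_{\mc S(u)}(g)=\int_\Delta H_u:\nabla^2g\,d\mu\quad\text{for }g\in C^\infty(\bar\Delta),\qquad\mc L_{\mc S(u)}(u)=nV.
\end{equation}
By dilating and mollifying, every $g\in\mc C$ is the limit in $L^1(\mu+\sigma)$ of convex functions in $C^\infty(\bar\Delta)$. Hence
\begin{equation}\label{eq_ineq}
\mc L_{\mc S(u)}(g)\geq\int_\Delta H_u:D^2g\geq0\qquad\text{for }g\in\mc C.
\end{equation}

Fix $o\in\Delta$ and put $\Delta_\eta=o+(1-\eta)(\Delta-o)$. If $\varphi\geq0$ is nondecreasing along the rays from $o$, then
\begin{equation}\label{eq_collar}
\int_{\Delta\setminus\Delta_\eta}\varphi\,d\mu\leq C\eta\int_{\p\Delta}\varphi\,d\sigma,\qquad0<\eta\leq1.
\end{equation}
This applies to every $g\in\mc C$ which is \emph{normalized}, meaning that $g\geq g(o)=0$. Recall also that on a compact subset of $\Delta$, the supremum norm and the Lipschitz constant of a convex function $g$ are at most $C\|g\|_{L^1(\Delta)}$.

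We call $(\Delta,K)$ \emph{semistable} if $\mc L_K\geq0$ on $\mc C$. In that case $\mc L_K$ vanishes on affine functions. We call $(\Delta,K)$ \emph{uniformly stable} if $\mc L_K$ vanishes on affine functions and, for some $\lambda>0$, $\mc L_K(g)\geq\lambda\int_{\p\Delta}g\,d\sigma$ for all normalized $g\in\mc C$. We use two known theorems.

\begin{theorem}[Chen--Li--Sheng \cite{CLS2}, Li--Lian--Sheng \cite{LLS}]\label{thm_LLS}
Let $K\in C^\infty(\bar\Delta)$. The equation $\mc S(u)=K$ has a solution in $\Pot$ if and only if $(\Delta,K)$ is uniformly stable.
\end{theorem}

In particular $K_v:=\mc S(v)$ is uniformly stable, with some constant $\lambda_v>0$.

\begin{theorem}[Sz\'ekelyhidi \cite{Sz1}, Li--Lian--Sheng \cite{LLS}]\label{thm_B}
There is a unique bounded concave function $B$ on $\Delta$ such that $(\Delta,B)$ is semistable and $\mc L_B(B)=0$.
\end{theorem}

Existence and uniqueness in $L^2$ are proved in \cite{Sz1}, and boundedness in \cite[\S6]{LLS}.

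\subsection{Cells and admissible solutions}\label{s_cells}

For a ball $D\subset\subset\Delta$ put $\|g\|_D=\inf_\ell\sup_D|g-\ell|$, where $\ell$ runs over the affine functions.

\begin{defn}
Let $(\Delta,K)$ be semistable. A point of $\Delta$ is \emph{stable} if it lies in an open ball $D\subset\subset\Delta$ such that, for some $\lambda>0$,
$$\mc L_K(g)\geq\lambda\|g\|_D\qquad\text{for all }g\in\mc C.$$
The \emph{cells} of $(\Delta,K)$ are the components of the open set of stable points. The other points of $\Delta$ form the \emph{thin set}. A cell $\Omega$ is \emph{uniformly stable} if $\mc L_K(g)\geq\lambda\inf_\ell\int_\Omega|g-\ell|\,d\mu$ for some $\lambda>0$ and all $g\in\mc C$.
\end{defn}

The following observation will be used several times. Let $O\subset\Delta$ be a connected open set which is a union of balls $D$ with $\sup_k\|g_k\|_D<\infty$, where the $g_k$ are convex. Subtract from $g_k$ a supporting affine function at a fixed point of $O$. Then $g_k$ is locally uniformly bounded on $O$, as one sees along chains of overlapping balls.

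Now let $\Omega\subset\Delta$ be any nonempty open convex set. Let $\Omega^*$ be the interior of $\bar\Omega$ relative to $\bar\Delta$, and put
$$M_\Omega=\bigcup_{p\in\Omega^*}\U_p,\qquad
\mc L^\Omega_K(g)=\int_{\bar\Omega\cap\p\Delta}g\,d\sigma-\int_\Omega Kg\,d\mu.$$
So $M_\Omega$ is the union of the orbits of those open faces of $\bar\Delta$ which meet $\Omega^*$.

\begin{defn}
A convex function $u$ on $\Omega$, with Legendre transform $f$, is an \emph{admissible solution} of $\mc S(u)=K$ if
\begin{enumerate}
\item[(i)] $\nabla u:\Omega\to\R^n$ is a $C^1$ diffeomorphism;
\item[(ii)] $\sqrt{-1}\p\bar\p f$ extends to a K\"ahler metric on $M_\Omega$ whose local potentials lie in $W^{4,r}_{loc}$ for all $r<\infty$;
\item[(iii)] $H_u\in L^1(\Omega)$ and
\begin{equation}\label{eq_flux}
\int_\Omega H_u:\nabla^2g\,d\mu=\mc L^\Omega_K(g)\qquad\text{for all }g\in C^\infty(\bar\Delta).
\end{equation}
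\end{enumerate}
\end{defn}

Identity \eqref{eq_flux} contains the equation $\mc S(u)=K$ in $\Omega$, and says that $\p\Omega\cap\Delta$ contributes no boundary term. On a chart the equation reads
$$f^{i\bar j}\p_i\p_{\bar j}\log\det(f_{k\bar l})=-K(z_1f_{z_1},\dots,z_nf_{z_n}).$$
If $K|_\Omega$ is affine, elliptic regularity shows that the metric is smooth on $M_\Omega$. It is then extremal, because its scalar curvature is an affine function of the moment map.

\begin{remark}
{\rm Cells agree with the pieces considered in \cite{D1,Sz1} in the following situation. Let the polytopes $P_j$ be the domains of linearity of a convex piecewise linear function $g_0$, and suppose that each $\mc L_K^{P_j}$ is nonnegative on convex functions. Since $\mc L_K=\sum\mc L_K^{P_j}$, we have $\mc L_K(g_0)=0$, and so each cell lies in some $P_j$. Any $P_j$ for which $\mc L^{P_j}_K(g)\geq\lambda\inf_\ell\int_{P_j}|g-\ell|\,d\mu$ on $\mc C$ is then a uniformly stable cell.}
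\end{remark}

\subsection{The weak Calabi flow}\label{s_flow}

Up to additive constants, the Calabi flow is $\p_t u=-\mc S(u)$. It is the gradient flow in $L^2(\Delta)$ of
$$\mc F_0(u)=-\int_\Delta\log\det\nabla^2u\,d\mu+\int_{\p\Delta}u\,d\sigma .$$
We use this formula on $\mc C\cap L^2$ and set $\mc F_0=+\infty$ elsewhere. More generally, put
$$\mc F_K(u)=-\int_\Delta\log\det\nabla^2u\,d\mu+\mc L_K(u).$$

The functional $\mc F_0$ is convex and lower semicontinuous. On sets where the boundary integral is bounded, lower semicontinuity is proved in \cite{ZZ}. This case suffices: by \eqref{eq_ineq} for $v$ and Jensen's inequality, $\int\log\det\nabla^2u$ grows at most logarithmically in the boundary integral when $\|u\|_{L^2}$ is bounded. From \eqref{eq_ibp}, \eqref{eq_ineq} and the concavity of $\log\det$, we see that $\mc S(u)$ belongs to the subdifferential $\p\mc F_0(u)$ for every $u\in\Pot$.

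By \cite[Ch.~III]{Br}, each $u(0)\in\Pot$ is the initial point of a unique Lipschitz curve $u:[0,\infty)\to L^2(\Delta)$ whose right derivative $-A_t$ satisfies
$$A_t\in\p\mc F_0(u(t))\qquad\text{for all }t\geq0.$$
Moreover $\|A_t\|_{L^2}$ is nonincreasing, and $\mc F_0(u(t))$ is Lipschitz with derivative $-\|A_t\|^2_{L^2}$ almost everywhere. We call $u(t)$ the \emph{weak Calabi flow} and $A_t$ its scalar curvature. This is the toric form of the construction in \cite{St,BDL}. By uniqueness, it equals the smooth Calabi flow for as long as the latter exists. Its orbit volumes are measured by $(\det\nabla^2u(t))^{-1/2}$.

\section{Estimates of the determinant}\label{s_det}

In this section $u\in\Pot$ and $\mc S(u)\leq K_o$, where $K_o\geq1$.

\subsection{The determinant and the volume of sections}

For $\xi_0\in\Delta$ let $\mathrm{Sec}_u(\xi_0)=\{\xi\in\bar\Delta\mid u(\xi)\leq\ell_{\xi_0}(\xi)+1\}$. The first bound below is due to Donaldson \cite{D2}, and the second is a local version of his argument.

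\begin{lemma}\label{lem_sec}
There is $C=C(\Delta,K_o)$ such that $\rho\leq C$ and
$$\rho(\xi_0)^{n+1}\leq C\,|\mathrm{Sec}_u(\xi_0)|^2\qquad\text{for all }\xi_0\in\Delta.$$
\end{lemma}
\pf Let $\bar\rho=\max\rho=\rho(\xi')$ and $R=\operatorname{diam}\Delta$. The function $\rho+\bar\rho|\xi-\xi'|^2/(2R^2)$ has an interior maximum, at which $\rho\geq\bar\rho/2$. There \eqref{eq_abreu} gives
$$0\geq-K_o\bar\rho+\bar\rho R^{-2}\operatorname{tr}H_u\geq-K_o\bar\rho+n\bar\rho R^{-2}(\bar\rho/2)^{1/n}.$$
Hence $\bar\rho\leq C$.

Put $a=\rho(\xi_0)$ and $E=\mathrm{Sec}_u(\xi_0)$. By John's lemma there is a convex quadratic function $Q$ with $0\leq Q\leq1$ on $E$ and $\det\nabla^2Q\geq c_n|E|^{-2}$. The function $\rho-\bar\rho(u-\ell_{\xi_0})+aQ/2$ is at least $a$ at $\xi_0$, and at most $a/2$ on $\p E$. So it has an interior maximum on $E$, at which $\rho\geq a/2$ and
$$0\geq-K_o\bar\rho-n\bar\rho+\frac{na}2\Big(\frac a2\,c_n|E|^{-2}\Big)^{1/n}.$$
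This is the second bound. \qed

\subsection{An integral estimate for the tangent planes}\label{s_tangent}

Fix $p\in\bar\Delta$ and coordinates adapted to $p$. Fix $\delta>0$ so small that $D_\delta(0)$ meets only the facets through $p$. Choose $t_0\in(0,\frac12]$ with $t_0\operatorname{diam}\Delta\leq\delta/4$. Then choose $s>0$ such that
\begin{equation}\label{eq_s}
s\sqrt n\leq\frac\delta{16},\qquad K_os\Big(\frac2{t_0}\Big)^n\leq\frac12,\qquad
\sum_{i\leq m}x_i^++\sum_{j>m}|x_j|+(C_p+1)h\leq\frac hs .
\end{equation}
The number $s$ does not depend on $u$. Put
$$Q=[\tfrac12,1]^m\times[-1,1]^{n-m},\qquad Z=\{\xi\mid|\xi|\leq\delta/2,\ \xi_i\geq s/4\text{ for }i\leq m\}.$$
Note that $Z$ is a compact subset of the \emph{open} polytope. In the rest of this section we assume
\begin{equation}\label{eq_hyp}
u\geq0\text{ on }\Delta,\qquad u\leq N\text{ on }Z.
\end{equation}
The constants $C$ depend on $\Delta,p,\delta,K_o$, but not on $N$.

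\begin{lemma}\label{lem_tan}
Let $q=-sy$ with $y\in Q$. Then
$$\int_\Delta\big(\ell_\xi(q)-2N\big)^+d\mu(\xi)\leq C.$$
\end{lemma}
\pf If $m=0$, then $q\in Z$ and $\ell_\xi(q)\leq u(q)\leq N$. Let $m\geq1$. The facets separating $q$ from $\Delta$ are $\{\xi_i=0\}$, $i\leq m$. Almost every point of $\Delta$ has a unique expression
$$\xi=q+t(b-q),\qquad t>1,$$
with $b$ in the interior of one of these facets. If it is the $i$-th one, then
$$d\mu=|q_i|\,t^{n-1}dt\,d\sigma(b),\qquad s/2\leq|q_i|\leq s.$$
Along such a ray, $\ell_\xi(q)=u-t\p_tu$ decreases from $+\infty$ to $-\infty$.

We claim that $\ell_\xi(q)\leq2N$ if $t\geq2/t_0$. Consider
$$\xi'=(1-t_0)q+t_0\xi=q+t_0t(b-q).$$
It satisfies $|\xi'|\leq\delta/2$, and $\xi'_i\geq(t_0t-1)|q_i|\geq s/2$ for $i\leq m$. So $\xi'\in Z$, and the claim follows from
$$N\geq u(\xi')\geq\ell_\xi(\xi')=(1-t_0)\ell_\xi(q)+t_0u(\xi)\geq(1-t_0)\ell_\xi(q).$$

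Let $\hat u$ be the convex function whose epigraph is the convex hull of the epigraph of $u$ and the half-line $\{q\}\times[2N,\infty)$. Put $d=u-\hat u\geq0$ on $\bar\Delta$. On each ray let $t_*\leq2/t_0$ be the parameter at which $\ell_\xi(q)=2N$. For $t\leq t_*$ the graph of $\hat u$ is the tangent line to the graph of $u$ drawn from $(q,2N)$. For $t\geq t_*$ we have $\hat u=u$. Thus $d$ is nonincreasing in $t$, it vanishes for $t\geq t_*$, and
\begin{equation}\label{eq_d}
d-t\p_td=(\ell_\xi(q)-2N)^+.
\end{equation}
By the first two properties and \eqref{eq_s},
$$K_o\int_\Delta d\,d\mu\leq K_os\Big(\frac2{t_0}\Big)^n\int_{\p\Delta}d\,d\sigma\leq\frac12\int_{\p\Delta}d\,d\sigma.$$
Together with \eqref{eq_ibp} and \eqref{eq_ineq}, this yields
$$\frac12\int_{\p\Delta}d\,d\sigma\leq\mc L_{\mc S(u)}(d)=nV-\mc L_{\mc S(u)}(\hat u)\leq nV.$$
Finally, integrate \eqref{eq_d} by parts along the rays:
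$$\int_\Delta(\ell_\xi(q)-2N)^+d\mu\leq(n+1)\int_\Delta d\,d\mu+s\int_{\p\Delta}d\,d\sigma\leq C.$$
\qed

\subsection{The upper bound on a coordinate chart}

From now on $\alpha=1/(n+1)$.

\begin{prop}\label{prop_upper}
Assume \eqref{eq_hyp}.
\begin{enumerate}
\item[(1)] For every $\kappa\in(0,\frac12]$ there is $y\in[1-\kappa,1]^m\times[-1,1]^{n-m}$ such that
\begin{equation}\label{eq_upper}
\log\rho\leq\langle y,x\rangle+\frac{f+2N}s+C_\kappa\qquad\text{on }\R^n.
\end{equation}
\item[(2)] $\|u\|_{C^\alpha(\bar\Delta\cap D_{\delta/8}(0))}\leq C(1+N)$.
\end{enumerate}
\end{prop}
\pf (1) We use the Alexandrov--Bakelman--Pucci method. Put
$$G=\log\rho-f/s,\qquad Q_\kappa=[1-\kappa,1-\kappa/2]^m\times[-1,1]^{n-m}\subset Q.$$
For $y\in Q_\kappa$, \eqref{eq_asym} and \eqref{eq_s} give
$$G-\langle y,x\rangle\leq-\frac\kappa2\sum_{i\leq m}x_i^--h+O(1).$$
So $G-\langle y,x\rangle$ attains its maximum on $\R^n$. Let $\Gamma$ be the compact set of all such maximum points, as $y$ ranges over $Q_\kappa$. Then $\nabla G(\Gamma)=Q_\kappa$. On $\Gamma$ we have $\nabla^2G\leq0$, and $-\sum f^{ij}G_{ij}=\mc S(u)+n/s$ by \eqref{eq_abreu}. Therefore
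$$|Q_\kappa|\leq\int_\Gamma\det(-\nabla^2G)\,dx\leq\Big(\frac{K_o}n+\frac1s\Big)^n\int_\Gamma\rho\,dx=C\,|\nabla f(\Gamma)|.$$

Since $\ell_\xi$ is affine, Lemma \ref{lem_tan} applied to the vertices of $Q$ gives
$$\int_\Delta\max_{y\in Q}\big(\ell_\xi(-sy)-2N\big)^+d\mu\leq C.$$
Hence there is $x_*\in\Gamma$ such that $\xi_*=\nabla f(x_*)$ satisfies $\ell_{\xi_*}(-sy)\leq2N+C_\kappa$ for all $y\in Q$. Take $y=\nabla G(x_*)$. By Lemma \ref{lem_sec},
$$\max_{\R^n}\big(G-\langle y,x\rangle\big)=\log\rho(\xi_*)+\frac{\ell_{\xi_*}(-sy)}s\leq\frac{2N}s+C_\kappa.$$

(2) Take $\kappa=\frac12$ and $q=-sy$. Then \eqref{eq_upper} reads
$$\log\rho\leq C+(2N-\ell_\xi(q))/s.$$
Let $\xi\in\Delta\cap D_{\delta/8}(0)$. The ball of radius $s/4$ about $2\xi-q$ lies in $Z$, so $\ell_\xi(2\xi-q)+s|x|/4\leq N$. Also $\ell_\xi(q)+\ell_\xi(2\xi-q)=2u(\xi)\geq0$. Consequently $\ell_\xi(q)\geq s|x|/4-N$, and
$$\log\rho\leq C+3N/s-|x|/4.$$
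We split the following integral at $|x|=24N/s$, and use $d\mu=\rho\,dx$:
$$\int_{\Delta\cap D_{\delta/8}(0)}|\nabla u|^{n+1}d\mu\leq V\Big(\frac{24N}s\Big)^{n+1}+C\int_{\R^n}|x|^{n+1}e^{-|x|/8}dx .$$
The convex set $\Delta\cap D_{\delta/8}(0)$ meets $Z$, so Morrey's inequality gives (2). \qed

Covering $\bar\Delta$ by finitely many such balls, we obtain a global bound.

\begin{corollary}\label{cor_holder}
If $u\in\Pot$, $u\geq0$ and $\mc S(u)\leq K_o$, then
$$\|u\|_{C^\alpha(\bar\Delta)}\leq C(\Delta,K_o)\,(1+\|u\|_{L^1(\Delta)}).$$
\end{corollary}

\section{Regularity on coordinate charts}\label{s_reg}

We keep the notation of \S\ref{s_tangent}. Constants may now depend on $N$.

\begin{theorem}\label{thm_local}
Let $u\in\Pot$ satisfy $|\mc S(u)|\leq K_o$ and \eqref{eq_hyp}. For every compact set $E\subset\U_p$ and every $r<\infty$, there is $C=C(\Delta,p,\delta,K_o,N,E,r)$ such that
$$C^{-1}\omega_o\leq\omega_u\leq C\omega_o\ \text{ on }E,\qquad\|f\|_{W^{4,r}(E)}\leq C.$$
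Moreover $|H_u|\leq C$ on a neighborhood of $p$ in $\bar\Delta$ that does not depend on $u$.
\end{theorem}
\pf Steps 2--4 adapt the arguments of Chen and Cheng \cite{CC}. We give them in full, since we need them with a barrier and with nonconstant scalar curvature. Write $\omega=\omega_u$ and $\mc S=\mc S(u)$. Let $\square$ and $\square_o$ be the complex Laplacians of $\omega$ and $\omega_o$. Put
$$F=\log(\omega^n/\omega_o^n),\qquad T=\operatorname{tr}_{\omega_o}\omega,\qquad T'=\operatorname{tr}_\omega\omega_o.$$
Then $T\leq Ce^FT'^{\,n-1}$ and $T'\leq Ce^{-F}T^{n-1}$.

\medskip\noindent{\it Step 1. The barrier and the integrability of $e^F$.}
Fix $\delta'\in(0,\frac12)$ with $2\delta'\bar\Delta\subset D_{\delta/8}(0)$. By Proposition \ref{prop_upper}(2), $u\leq C$ on $2\delta'\bar\Delta$. Together with $u\geq0$, this gives $2\delta'h-C\leq f\leq h$. So the smooth function $\theta=f-\delta'f_o$ on $\U_p$ satisfies
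\begin{equation}\label{eq_theta}
\delta'h-C\leq\theta\leq h+C,\qquad\sqrt{-1}\p\bar\p\theta=\omega-\delta'\omega_o.
\end{equation}
We have $\det(f_{i\bar j})=\rho\,e^{-x_1-\dots-x_n}$. Thus \eqref{eq_upper} gives, on each compact subset of $\U_p$,
$$e^F\leq C_\kappa|z_1\cdots z_m|^{-2\kappa}.$$
As $\kappa$ is arbitrary, $e^F$ is bounded in $L^r_{loc}(\U_p)$ for every $r<\infty$.

\medskip\noindent{\it Step 2. The lower bound of $F$.}
The Aubin--Yau inequality gives
$$\square\log T\geq\frac{\square_oF}T-C_1T',$$
where $C_1$ depends only on $\omega_o$. Also $\square F=-\mc S+\operatorname{tr}_\omega\mathrm{Ric}(\omega_o)$. For a fixed large $\Lambda$, the function $P=F+\Lambda\theta$ therefore satisfies
\begin{equation}\label{eq_P}
\square P\leq C_2-(C_1+1)T'.
\end{equation}
By \eqref{eq_theta}, $P$ attains its minimum on $\U_p$. At that point $T'\leq C$, and so $F\geq-C$. Since $\theta\geq-C$, we conclude that $P\geq-C$ on $\U_p$. In particular $F$ is bounded below on compact subsets.

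\medskip\noindent{\it Step 3. The integrability of $T$ and $T'$.}
Fix $r\geq2$ and put
$$U=Te^{-(r+1)P},\qquad R=(r+1)P-F,\qquad I=\int U^r|\nabla\log U|^2_\omega\,\omega^n.$$
In this step all integrals are over $\U_p$. We may take $\Lambda$ so large that, by \eqref{eq_PL}, $e^{-\Lambda\theta}$ vanishes to high order along $M\setminus\U_p$. Integration by parts then produces no boundary terms. By \eqref{eq_P},
$$\square\log U\geq\frac{\square_oF}T+T'-(r+1)C_2.$$
Multiplying by $U^r\omega^n$ and integrating, we get
\begin{equation}\label{eq_I}
-rI\geq\int U^r\big(T'-(r+1)C_2\big)\omega^n+\int U^{r-1}e^{-R}\,\square_oF\,\omega_o^n.
\end{equation}
Since $R=rF+(r+1)\Lambda\theta$ and $\square_o\theta\leq T$, we have $\square_oF\geq r^{-1}\square_oR-2\Lambda T$. Note that $U^{r-1}e^{-R}T\omega_o^n=U^r\omega^n$ and $|\nabla\cdot|^2_{\omega_o}\leq T|\nabla\cdot|_\omega^2$. Hence
\begin{align*}
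\int U^{r-1}e^{-R}\square_oR\,\omega_o^n
&=\int U^{r-1}e^{-R}\big(|\nabla R|_{\omega_o}^2-(r-1)\Re\langle\nabla\log U,\nabla R\rangle_{\omega_o}\big)\omega_o^n\\
&\geq-\frac{(r-1)^2}4\,I.
\end{align*}
Substituting in \eqref{eq_I}, we find $\int U^r(T'-C_3)\,\omega^n\leq0$ with $C_3=(r+1)C_2+2\Lambda$. It follows that
$$\int U^r\omega^n\leq2\int_{\{T'\leq2C_3\}}U^r\omega^n.$$
On $\{T'\leq2C_3\}$ we have $T\leq Ce^F$, so $U\leq Ce^{-rP-\Lambda\theta}\leq C$ by Step 2. Therefore $\int U^r\omega^n\leq C$. By Steps 1 and 2 and H\"older's inequality, $T$ and $T'$ are bounded in $L^r_{loc}(\U_p)$ for every $r<\infty$.

\medskip\noindent{\it Step 4. Pointwise bounds.}
We work in a coordinate ball in $\U_p$. Put $G=\log\det(f_{i\bar j})$ and $T_0=\sum f_{i\bar i}$. Norms refer to $\omega$, except that $|\cdot|_0$ is Euclidean. The letter $b$ stands for functions bounded by a polynomial in $T$ and $T'$, such as $e^{\pm G}$ and $T_0$. By Step 3 these are bounded in every $L^r$.

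We have $\square G=-\mc S$ and $\mathrm{Ric}(\omega)=-\sqrt{-1}\p\bar\p G$. The Bochner formula gives
$$e^{-G/2}\square\big(e^{G/2}|\nabla G|^2\big)=\big|G_{,ij}+\tfrac12G_iG_j\big|^2+|G_{i\bar j}|^2-2\Re\langle\nabla\mc S,\nabla G\rangle-\tfrac12\mc S|\nabla G|^2,$$
the Ricci term being cancelled by the derivative of the weight. Also
$$\square T_0\geq\sum G_{i\bar i}\geq-T_0|G_{i\bar j}|.$$
So $Y=e^{G/2}|\nabla G|^2+T_0+1$ satisfies
$$\square Y\geq-2e^{G/2}\Re\langle\nabla\mc S,\nabla G\rangle-bY.$$
Multiply by $\chi^2Y^\beta\omega^n$, where $\chi$ is a cut-off function and $\beta\geq1$, and integrate. The derivative of $\mc S$ is removed by an integration by parts:
\begin{align*}
&\int\chi^2Y^\beta e^{G/2}\Re\langle\nabla\mc S,\nabla G\rangle\,\omega^n\\
&\quad=-\int\mc Se^{G/2}\Big[\chi^2Y^\beta\big(\tfrac12|\nabla G|^2-\mc S\big)+\Re\langle\nabla(\chi^2Y^\beta),\nabla G\rangle\Big]\omega^n.
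\end{align*}
Using $|\mc S|\leq K_o$, $e^{G/2}|\nabla G|^2\leq Y$ and the Cauchy--Schwarz inequality, we obtain for $W=Y^{(\beta+1)/2}$
$$\int|\nabla(\chi W)|^2\omega^n\leq\beta^2\int b\,(\chi^2+|\nabla\chi|_0^2)W^2\omega^n.$$
By H\"older's inequality it follows that, in Euclidean norms and for any small $\epsilon>0$,
$$\|\nabla(\chi W)\|_{L^{2-\epsilon}}\leq C_\epsilon\beta\,\|\chi\|_{C^1}\|W\|_{L^{2+\epsilon}(\operatorname{supp}\chi)}.$$
Fix $\epsilon$ so that the Sobolev conjugate of $2-\epsilon$ in $\R^{2n}$ exceeds $2+\epsilon$. Moser iteration, followed by the usual interpolation on concentric balls, bounds $\sup Y$ on a smaller ball by $C\|Y\|_{L^1}$. To bound this norm, multiply $\square G=-\mc S$ by $\chi^2e^{-G/2}\omega^n$ and integrate. This gives
$$\int\chi^2e^{-G/2}|\nabla G|^2\omega^n\leq\int b\,(\chi^2+|\nabla\chi|_0^2)\,\omega^n\leq C.$$
The left side is a constant multiple of the Euclidean integral of $\chi^2e^{G/2}|\nabla G|^2$.

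Thus $Y$ is locally bounded. Together with Step 2, this shows that $\omega$ is locally uniformly equivalent to $\omega_o$, and that $G$ is locally uniformly Lipschitz. The interior estimate for the complex Monge--Amp\`ere equation with bounded Laplacian and positive H\"older right side \cite{W} now bounds $f$ in $C^{2,\gamma}$, for some $\gamma>0$. The linear theory, applied to $\square G=-\mc S$ and then to the derivatives of $\log\det(f_{i\bar j})=G$, gives the $W^{4,r}$ bound.

Finally, let $\xi\in\delta'\Delta$. Then $\xi+\delta'\bar\Delta\subset2\delta'\bar\Delta$, and convexity gives $\delta'h(x)\leq C$. So $z$ lies in a fixed compact subset of $\U_p$, where $u^{ij}=z_i\bar z_jf_{i\bar j}$ is bounded. \qed

\section{Convergence theorems}\label{s_conv}

\subsection{The limit on one piece}

\begin{prop}\label{prop_piece}
Let $u_k\in\Pot$ with $u_k\geq0$. Suppose that $K_k=\mc S(u_k)$ satisfies $|K_k|\leq K_o$ and converges weak-$*$ to $K$, and that the $u_k$ are uniformly bounded on a ball $D\subset\Delta$. Then there are a subsequence, an open convex set $\Omega$ with $D\subset\Omega\subset\Delta$, and an admissible solution $u$ of $\mc S(u)=K$ on $\Omega$, such that:
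\begin{enumerate}
\item[(1)] $u_k\to u$ locally uniformly on $\Omega^*$, and $u_k(\xi_k)\to\infty$ whenever $\xi_k\to\xi\notin\bar\Omega$;
\item[(2)] $u_k\to u$ in $C^2_{loc}(\Omega)$, and $\omega_{u_k}\to\omega_u$ in $C^1_{loc}(M_\Omega)$;
\item[(3)] $(\Delta,K)$ is semistable, and $\Omega$ is contained in one of its cells;
\item[(4)] $\mc L_K^\Omega(\min\{u,c\})\leq n|\Omega|$ for every constant $c$.
\end{enumerate}
\end{prop}
\pf {\it Step 1. Convergence.} The Legendre transforms $f_k$ are uniformly Lipschitz, and $f_k(0)=-\min u_k$ is bounded. So a subsequence converges locally uniformly to a convex function $f$. Let $u$ be the Legendre transform of $f$, and let $\Omega$ be the interior of $\{u<\infty\}$. Then $u_k\to u$ locally uniformly in $\Omega$, and $\liminf u_k(\xi_k)\geq u(\xi)$ whenever $\xi_k\to\xi$ (see \cite[Theorems 7.17 and 11.34]{RW}).

Let $p\in\Omega^*$. For small $\delta$ we have $\Delta\cap D_\delta(p)\subset\Omega$, so \eqref{eq_hyp} holds with $N$ independent of $k$. Proposition \ref{prop_upper}(2) and Theorem \ref{thm_local} now give (1), (2) and condition (ii) of admissibility. In particular $\nabla^2f>0$. The open set $\nabla f(\R^n)$ lies between $\Omega$ and $\{u<\infty\}$, so it equals $\Omega$. This is condition (i).

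By \eqref{eq_ineq},
\begin{equation}\label{eq_lower}
\mc L_K(g)\geq\int_\Omega H_u:D^2g\qquad\text{for }g\in\mc C.
\end{equation}
Taking $g=|\xi|^2$ shows that $H_u\in L^1(\Omega)$. For a convex function $g$ and a ball $D'$, the quantity $\|g\|_{D'}$ is at most a constant times the mass of $\operatorname{tr}D^2g$ on the doubled ball. So \eqref{eq_lower} implies (3).

\medskip\noindent{\it Step 2. The boundary term is nonnegative.} It remains to prove \eqref{eq_flux} and (4). Put
$$\Sigma=\bar\Omega\setminus\Omega^*,\qquad\mc R(g)=\mc L_K^\Omega(g)-\int_\Omega H_u:\nabla^2g\,d\mu.$$
The set $\Sigma$ is compact. It is $\mu$-null, and also $\sigma$-null: for each facet $F$, the interior of the convex set $\bar\Omega\cap F$ in the hyperplane of $F$ lies in $\Omega^*$. We claim the following for $g\in C^\infty(\bar\Delta)$.
\begin{enumerate}
\item[(a)] If $g$ vanishes near $\Sigma$, then $\mc R(g)=0$.
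\item[(b)] If $g$ is convex and nonnegative, then $\mc R(g)\geq0$.
\end{enumerate}
In case (a), the function equal to $g$ on $\bar\Omega$ and to $0$ elsewhere is smooth on $\bar\Delta$. We apply \eqref{eq_ibp} to it and pass to the limit. This is allowed because, by Theorem \ref{thm_local}, the $H_{u_k}$ are uniformly bounded on compact subsets of $\Omega^*$.

For (b) we may assume $g>0$. Put
$$\varphi_k=(g-\epsilon u_k)^+=\max\{g,\epsilon u_k\}-\epsilon u_k.$$
By \eqref{eq_ibp} and \eqref{eq_ineq},
$$\mc L_{K_k}(\varphi_k)\geq\int_{\{\epsilon u_k<g\}}H_{u_k}:\nabla^2g\,d\mu-\epsilon nV.$$
The $\varphi_k$ are uniformly bounded. They tend to $(g-\epsilon u)^+$ on $\Omega^*$ and to $0$ outside $\bar\Omega$. Letting $k\to\infty$ and then $\epsilon\to0$ gives (b).

\medskip\noindent{\it Step 3. The boundary term vanishes.} By (a) we may assume that $\Sigma\neq\emptyset$. We first show that $\Sigma$ is an extreme subset of $\bar\Omega$. Let $\xi$ lie on the open segment from $p\in\Omega^*$ to $p'\in\bar\Omega$. Choose $p''\in\Omega^*$ strictly between $p$ and $\xi$. The points $p''$ and $\xi$ lie on the same facets, and all of these contain $p'$. Consider the homothety with center $p'$ which sends $p''$ to $\xi$. It maps $\bar\Omega$ into itself, and it maps a neighborhood of $p''$ in $\bar\Delta$ onto a neighborhood of $\xi$ in $\bar\Delta$. Hence $\xi\in\Omega^*$, as required.

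Let $g\in C^\infty(\bar\Delta)$ be convex and positive, and let $E\subset\Omega^*$ be compact. Define a lower semicontinuous function $\psi$ on $\bar\Omega$ by
$$\psi=-2-\max g\ \text{ on }E,\qquad\psi=\tfrac12\ \text{ on }\bar\Omega\setminus E.$$
Its convex envelope is lower semicontinuous, and equals $\frac12$ on the extreme set $\Sigma$. So for each $\xi\in\Sigma$ there is an affine function which lies below $\psi$ and is positive at $\xi$. We take the maximum of finitely many of these and mollify. This gives a smooth convex function $\gamma$ on $\R^n$ with
$$\gamma>0\text{ on }\Sigma,\qquad\gamma<1\text{ on }\bar\Omega,\qquad g+\gamma<-1\text{ on }E.$$
Choose $0<\eta<\min_\Sigma\gamma$, and a smooth convex nondecreasing function $\zeta$ on $\R$ with $\zeta(t)=t^+$ for $|t|\geq\eta$. Then $\zeta(g+\gamma)-\zeta(\gamma)-g$ vanishes near $\Sigma$. By (a) and (b),
\begin{align*}
0\leq\mc R(g)&=\mc R(\zeta(g+\gamma))-\mc R(\zeta(\gamma))\leq\mc L_K^\Omega(\zeta(g+\gamma))\\
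&\leq(1+\max g)\,(\sigma+K_o\mu)(\bar\Omega\setminus E).
\end{align*}
The right side tends to zero as $E$ exhausts $\Omega^*$. So $\mc R(g)=0$. Every smooth function on $\bar\Delta$ is a difference of two positive convex ones, and \eqref{eq_flux} follows.

Finally, \eqref{eq_ibp} and \eqref{eq_ineq} give
$$\mc L_{K_k}((c-u_k)^+)=\mc L_{K_k}(\max\{c,u_k\})-nV\geq-n|\{u_k\leq c\}|.$$
In the limit, $\mc L^\Omega_K((c-u)^+)\geq-n|\Omega|$. Since $\mc L_K^\Omega(c)=0$ by \eqref{eq_flux}, this is (4). \qed

For positive definite matrices $H$ and $H'$ we have
\begin{equation}\label{eq_matrix}
H:H'^{-1}+H':H^{-1}-2n=\sum_j(\lambda_j+\lambda_j^{-1}-2)\geq0,
\end{equation}
where the $\lambda_j$ are the eigenvalues of $HH'^{-1}$. Equality holds only if $H=H'$.

\begin{lemma}\label{lem_unique}
Let $u$ and $u'$ be two limits given by Proposition \ref{prop_piece}, with the same $K$ and $\Omega$. If both belong to $L^1(\Omega)$, then $u-u'$ is affine.
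\end{lemma}
\pf Letting $c\to\infty$ in (4) gives $\mc L_K^\Omega(u)\leq n|\Omega|$. The dilations of $u$ about a point of $\Omega$ are $C^2$ near $\bar\Omega$, so they can be inserted in the identity \eqref{eq_flux} for $u'$. By Fatou's lemma,
$$\int_\Omega H_{u'}:\nabla^2u\,d\mu\leq\mc L^\Omega_K(u)\leq n|\Omega|.$$
The same holds with $u$ and $u'$ interchanged. Add the two inequalities and use \eqref{eq_matrix}. \qed

\subsection{Proof of Theorem \ref{thm_cpt}}

Pass to a subsequence such that $\mc S(u_k)$ converges weak-$*$, and such that $\|u_k\|_D$ has a limit in $[0,\infty]$ for each ball $D\subset\subset\Delta$ with rational center and radius. Let $O$ be the union of the balls for which the limit is finite, and let $\Omega_i$ be its components. The set $O$ does not change when we pass to further subsequences.

Subtract from $u_k$ its tangent plane at a point of $\Omega_i$. Then $u_k$ is locally uniformly bounded on $\Omega_i$, so Proposition \ref{prop_piece} gives a convex set $\Omega\supset\Omega_i$. Since $\Omega\subset O$ and $\Omega$ is connected, $\Omega=\Omega_i$. A diagonal argument proves (1).

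Suppose that $\rho_{u_k}(\xi_k)\geq a>0$ and $\xi_k\to\xi$, along some subsequence. By Lemma \ref{lem_sec}, the convex sets $\mathrm{Sec}_{u_k}(\xi_k)$ have volume bounded below. So infinitely many of them contain a common ball. Apply Proposition \ref{prop_piece} to $u_k-\ell_{\xi_k}$, which vanishes at $\xi_k$. We have shown:
\begin{equation}\label{eq_thick}
\parbox{0.85\textwidth}{if $\rho_{u_k}(\xi_k)\geq a>0$ and $\xi_k\to\xi$, then a subsequence of $u_k-\ell_{\xi_k}$ converges as in Proposition \ref{prop_piece}, with $\xi\in\bar\Omega$.}
\end{equation}
This set $\Omega$ is contained in some $\Omega_i$. Therefore $\rho_{u_k}\to0$ at every point outside $\bigcup\bar\Omega_i$. The boundaries $\p\Omega_i$ are null sets, so (2) follows.

By Proposition \ref{prop_piece}(3), every point of $O$ is stable. If $\mc L_K(u_k)$ is bounded, then by definition every stable point lies in $O$. This proves (3). \qed

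\subsection{Proof of Theorem \ref{thm_semi}}\label{s_semi}

Choose uniformly bounded functions $K_j'\in C^\infty(\bar\Delta)$ converging to $K$ in $L^1$. After correcting them by small affine functions, we may assume that $\mc L_{K_j'}$ vanishes on affine functions. For normalized $g\in\mc C$, \eqref{eq_collar} gives
$$\int_\Delta|K_j'-K|\,g\,d\mu\leq\big(C\eta+C_\eta\|K_j'-K\|_{L^1}\big)\int_{\p\Delta}g\,d\sigma.$$
Given $\epsilon\in(0,1)$, choose $\eta$ and then $j\geq1/\epsilon$ so that the bracket is at most $\epsilon\lambda_v/2$. Put $K_\epsilon=(1-\epsilon)K_j'+\epsilon K_v$. Then
$$\mc L_{K_\epsilon}(g)\geq(1-\epsilon)\mc L_K(g)+\frac{\epsilon\lambda_v}2\int_{\p\Delta}g\,d\sigma.$$
By Theorem \ref{thm_LLS} there is $u_\epsilon\in\Pot$ with $\mc S(u_\epsilon)=K_\epsilon$. By \eqref{eq_ibp},
\begin{equation}\label{eq_tame}
\mc L_K(u_\epsilon)\leq\frac{nV}{1-\epsilon}.
\end{equation}
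Now apply Theorem \ref{thm_cpt} along a sequence $\epsilon\to0$. \qed

\section{Estimates along the Calabi flow}\label{s_est}

In this section $u(t)$ is a weak Calabi flow, and constants may depend on $u(0)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2(\Delta)$. Since $\mc F_0(u(t))<\infty$, the matrix $H_{u(t)}=(\nabla^2u(t))^{-1}$ is defined almost everywhere. Apply the subgradient inequality to $(1\pm\epsilon)u(t)$ and to $u(t)+\epsilon g$, and let $\epsilon\downarrow0$. This gives
\begin{equation}\label{eq_EL}
\mc L_{A_t}(u(t))=nV,\qquad\mc L_{A_t}(g)\geq\int_\Delta H_{u(t)}:\nabla^2g\,d\mu\geq0\quad\text{for }g\in\mc C\cap L^2.
\end{equation}

\subsection{The decay of the Calabi energy}

Put $\psi(t)=u(t)+tB$ and $e(t)=\|A_t\|^2-\|B\|^2$.

\begin{prop}\label{prop_rate}
For $t\geq1$,
$$\|\psi(t)\|^2\leq Ct,\qquad\|A_t-B\|^2\leq e(t)\leq C/t,\qquad\mc L_B(u(t))\leq C.$$
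\end{prop}
\pf Since $\mc L_B(B)=0$, we have
$$b(t):=\langle A_t-B,B\rangle=\mc L_{A_t}(-B)\geq0,\qquad e(t)=\|A_t-B\|^2+2b(t).$$
By \eqref{eq_EL}, $\langle A_t-B,u(t)\rangle=\mc L_B(u(t))-nV$. Therefore
\begin{equation}\label{eq_LB}
\mc L_B(u(t))\leq nV+\langle A_t-B,\psi(t)\rangle.
\end{equation}
As $\p_t\psi=B-A_t$, it follows that for almost every $t$
\begin{equation}\label{eq_psi}
\frac12\frac d{dt}\|\psi\|^2\leq nV-\mc L_B(u(t))\leq nV.
\end{equation}
This proves the first bound. Next,
\begin{equation}\label{eq_FB}
\frac d{dt}\mc F_B(u(t))=-\langle A_t-B,A_t\rangle=-\|A_t-B\|^2-b(t)\leq-\frac{e(t)}2.
\end{equation}

Let $T\geq1$. For $T/4\leq t\leq T/2$ consider the convex function
$$g_t=\tfrac14u(T)-(t-\tfrac T4)B.$$
We have $\nabla^2g_t\geq\frac14\nabla^2u(T)$ and $\mc L_B(g_t)=\frac14\mc L_B(u(T))\leq\mc L_B(u(T))$. Hence
$$\mc F_B(g_t)\leq\mc F_B(u(T))+nV\log4.$$
Also $u(t)-g_t=\psi(t)-\frac14\psi(T)$, and $A_t-B\in\p\mc F_B(u(t))$. The subgradient inequality thus gives
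$$\mc F_B(u(t))-\mc F_B(u(T))\leq nV\log4-\frac12\frac d{dt}\big\|\psi(t)-\tfrac14\psi(T)\big\|^2.$$
Integrate over $[T/4,T/2]$, and use the first bound and the monotonicity of $\mc F_B(u(t))$. We find
$$\mc F_B(u(T/2))-\mc F_B(u(T))\leq C.$$
Since $e$ is nonincreasing, \eqref{eq_FB} now gives $Te(T)\leq C$. The last bound follows from the first two and \eqref{eq_LB}. \qed

\subsection{Approximation by metrics of bounded scalar curvature}

The following truncation is taken from \cite[\S3]{LLS}.

\begin{lemma}\label{lem_trunc}
Let $0<\eta<1$. Every normalized $g\in\mc C$ can be written as $g=\hat g+d$, where
\begin{enumerate}
\item[(1)] $\hat g$ is convex and normalized, and $\|\hat g\|_{C^{0,1}(\bar\Delta)}\leq C_\eta\|g\|_{L^1}$;
\item[(2)] $d\geq0$ vanishes on $\Delta_\eta$, and is nondecreasing along the rays from $o$.
\end{enumerate}
\end{lemma}
\pf Take $c=C_\eta\|g\|_{L^1}$ so large that every supporting affine function $\ell$ of $g$ at a point of $\Delta_\eta$ has $\ell(o)\geq-c$. Let $\hat g$ be the supremum of all affine functions $\ell\leq g$ with $\ell(o)\geq-c$. These functions lie below $C\|g\|_{L^1}$ on a fixed ball about $o$, so their slopes are at most $C_\eta\|g\|_{L^1}$. Along a ray from $o$, $\hat g$ agrees with $g$ until the tangent line passes through $(o,-c)$, and follows that line afterwards. So $d$ is convex along the ray and vanishes on its part in $\Delta_\eta$. \qed

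By \eqref{eq_collar}, if $|A|\leq K_o$ and $\eta$ is small in terms of $K_o$, then
\begin{equation}\label{eq_Ld}
\mc L_A(d)\geq\frac12\int_{\p\Delta}d\,d\sigma.
\end{equation}

\begin{prop}\label{prop_shadow}
For large $t$ there are potentials $w_t\in\Pot$ with $|\mc S(w_t)|\leq C$, such that, as $t\to\infty$:
\begin{enumerate}
\item[(1)] $\mc S(w_t)\to B$ in $L^1(\Delta)$;
\item[(2)] the nonnegative measure
$$\mathfrak m_t=H_{w_t}:D^2u(t)+\big(H_{u(t)}:\nabla^2w_t-2n\big)d\mu$$
tends to zero on every compact subset of $\Delta$.
\end{enumerate}
\end{prop}
\pf Let $\|\cdot\|_*$ be the norm dual to $C^\alpha(\bar\Delta)$.

\medskip\noindent{\it Step 1. Construction of $w_t$.}
Write $A_t-B=a'+a''$, where $a'$ is the restriction of $A_t-B$ to $\{|A_t-B|\leq1\}$. By Proposition \ref{prop_rate},
$$\|a''\|_{L^1}\leq\|A_t-B\|^2\leq C/t.$$
Partition $\Delta$ into sets of diameter at most $Ct^{-1/n}$ and volume at least $1/t$. Let $\bar a$ be the function obtained by averaging $a''$ over each of these sets. Then
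$$|\bar a|\leq C,\qquad\|\bar a\|_{L^1}\leq C/t,\qquad\|a''-\bar a\|_*\leq Ct^{-1-\alpha/n}.$$
Approximate $B+a'+\bar a$ to within $t^{-2}$ in $L^1$ by a smooth function with the same bound, and correct the result by a small affine function. We obtain $A'_t\in C^\infty(\bar\Delta)$ such that $\mc L_{A_t'}$ vanishes on affine functions and
$$|A_t'|\leq C,\qquad A_t'\to B\text{ in }L^1,\qquad\|A_t'-A_t\|_*\leq Ct^{-1-\alpha/n}.$$
Put
$$\epsilon=t^{-1-\alpha/(2n)},\qquad K_t=(1-\epsilon)A'_t+\epsilon K_v.$$
Then $\|A_t'-A_t\|_*=o(\epsilon)$ and $\|K_t-A_t\|_*=o(1/t)$. For $g\in C^\alpha(\bar\Delta)$,
\begin{equation}\label{eq_Kt}
\mc L_{K_t}(g)\geq(1-\epsilon)\mc L_{A_t}(g)+\epsilon\mc L_{K_v}(g)-o(\epsilon)\|g\|_{C^\alpha}.
\end{equation}

Let $g\in\mc C$ be normalized, and write $g=\hat g+d$ with a fixed small $\eta$. Apply \eqref{eq_Kt} and \eqref{eq_EL} to $\hat g$, and \eqref{eq_Ld} to $d$. For large $t$ this gives
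$$\mc L_{K_t}(g)\geq\epsilon\lambda_v\int_{\p\Delta}\hat g\,d\sigma+\frac12\int_{\p\Delta}d\,d\sigma-o(\epsilon)\|g\|_{L^1}\geq\frac{\epsilon\lambda_v}2\int_{\p\Delta}g\,d\sigma.$$
By Theorem \ref{thm_LLS} there is a normalized $w_t\in\Pot$ with $\mc S(w_t)=K_t$. Clearly $|K_t|\leq C$, and (1) holds.

\medskip\noindent{\it Step 2. Testing the equation for $u(t)$ with $w_t$.}
By Corollary \ref{cor_holder}, $\|w_t\|_{C^\alpha}\leq C(1+\mc L_{K_v}(w_t))$. Take $g=w_t$ in \eqref{eq_Kt}. Since $\mc L_{K_t}(w_t)=nV$, we get $nV\geq(1-\epsilon)\mc L_{A_t}(w_t)-o(\epsilon)$. By \eqref{eq_EL},
\begin{equation}\label{eq_one}
\int_\Delta H_{u(t)}:\nabla^2w_t\,d\mu\leq nV+o(1).
\end{equation}

\medskip\noindent{\it Step 3. Testing the equation for $w_t$ with $u(t)$.}
Here we must truncate, because $u(t)$ is not known to be bounded. Let $u$ be $u(t)$ minus a supporting affine function at $o$. By Proposition \ref{prop_rate}, $\|u\|_{L^1}\leq Ct$ and $\mc L_B(u)\leq C$. Fix a small $\eta$, and write $u=\hat u+d$ as in Lemma \ref{lem_trunc}. In this step the constants may depend on $\eta$. We have $\|\hat u\|_{C^{0,1}}\leq Ct$. By \eqref{eq_Ld} and $\mc L_B(\hat u)\geq0$,
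$$\int_{\p\Delta}d\,d\sigma\leq2\mc L_B(d)\leq C,\qquad\text{hence}\qquad\int_\Delta d\,d\mu\leq C.$$
The functions $d/t$ are uniformly Lipschitz on compact subsets of $\Delta$, and tend to zero in $L^1$. So $d=o(t)$ uniformly on compact subsets.

Put $c=2\max\hat u\leq Ct$ and
$$\varphi=\min\{u,c\}-\hat u=\min\{d,c-\hat u\}.$$
Then $\min\{d,c/2\}\leq\varphi\leq2\min\{d,c/2\}$. Applying \eqref{eq_collar} to $\min\{d,c/2\}$, we see that $\mc L_B(\varphi)\geq0$ when $\eta$ is small. For every $\eta'\in(0,1)$,
$$\|\varphi\|^2\leq\sup_{\Delta_{\eta'}}d\cdot\int_\Delta d\,d\mu+c\int_{\Delta\setminus\Delta_{\eta'}}d\,d\mu\leq o(t)+C\eta't.$$
Thus $\|\varphi\|^2=o(t)$. By Proposition \ref{prop_rate},
$$\mc L_{A_t}(\varphi)\geq\mc L_B(\varphi)-\|A_t-B\|\,\|\varphi\|\geq-o(1).$$
Now $\hat u=u-(u-c)^+-\varphi$, and $(u-c)^+$ is convex. So \eqref{eq_EL} gives $\mc L_{A_t}(\hat u)\leq nV+o(1)$. Since $u=\hat u$ on $\Delta_\eta$, \eqref{eq_ineq} yields
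\begin{equation}\label{eq_two}
\int_{\Delta_\eta}H_{w_t}:D^2u(t)\leq\mc L_{K_t}(\hat u)\leq\mc L_{A_t}(\hat u)+Ct\|K_t-A_t\|_*\leq nV+o(1).
\end{equation}

By \eqref{eq_matrix}, $\mathfrak m_t\geq0$. Adding \eqref{eq_one} and \eqref{eq_two}, we obtain
$$\limsup_{t\to\infty}\mathfrak m_t(\Delta_\eta)\leq2n|\Delta\setminus\Delta_\eta|.$$
The measure $\mathfrak m_t$ does not depend on the number $\eta$ chosen in Step 3. Letting $\eta\to0$ proves (2). \qed

\section{Proof of Theorem \ref{thm_main}}\label{s_proof}

Since $-B\in\mc C$ and $\mc L_B(-B)=0$, the function $B$ is affine near each stable point, and hence on each cell. So (1) follows from Theorem \ref{thm_semi} and \S\ref{s_cells}. Part (2) is contained in Proposition \ref{prop_rate}.

\subsection{Convergence on the cells and collapse on the thin set}

Let $w_t$ be given by Proposition \ref{prop_shadow}. By \eqref{eq_matrix}, as $t\to\infty$,
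\begin{equation}\label{eq_close}
\parbox{0.85\textwidth}{the eigenvalues of $H_{w_t}\nabla^2u(t)$ and their reciprocals tend to $1$ in $L^1_{loc}(\Delta)$, and the singular part of $H_{w_t}:D^2u(t)$ tends to zero on compact sets.}
\end{equation}
Along any sequence $t_k\to\infty$, the potentials $w_{t_k}$ have bounded scalar curvature converging weak-$*$ to $B$. So \eqref{eq_thick} and Proposition \ref{prop_piece} apply to them.

\medskip\noindent{\bf Proof of (4).} By \eqref{eq_thick} and Proposition \ref{prop_piece}(3), $\rho_{w_t}(\xi)\to0$ unless $\xi$ lies in the closure of a cell. So $\rho_{w_t}\to0$ almost everywhere on the thin set. By \eqref{eq_close}, $\det H_{u(t)}/\rho_{w_t}\to1$ in measure. This gives (4). \qed

\noindent{\bf Proof of (3).} By a diagonal argument it suffices to treat one cell $\Omega$. Since $\mc L_B(u(t))\leq C$, the functions $u(t_k)$ are locally uniformly bounded on $\Omega$ modulo affine functions. So we may assume that they converge locally uniformly to a convex function $u_\infty$ on $\Omega$.

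Fix a ball $D\subset\subset\Omega$. The measures $D^2u(t_k)$ have bounded mass on $D$. Hence $|\nabla^2u(t_k)|\leq C$ on a subset of $D$ of measure at least $|D|/2$. By \eqref{eq_close}, there are points $\xi_k\in D$ with $\rho_{w_{t_k}}(\xi_k)\geq a>0$. By \eqref{eq_thick}, a subsequence of $w_{t_k}$ converges, modulo affine functions, to an admissible solution $w$ on a convex set $\Omega'$ whose closure meets $\bar D$. The set $\Omega'$ meets $\Omega$ and lies in a cell, so $\Omega'\subset\Omega$.

On compact subsets of $\Omega'$, $H_{w_{t_k}}$ converges uniformly to the positive definite matrix $H_w$. So \eqref{eq_close} shows that, on these subsets, $D^2u(t_k)\to D^2w$ in total variation and $H_{u(t_k)}\to H_w$ in $L^1$. In particular $u_\infty-w$ is affine on $\Omega'$. Now $|\nabla w|\to\infty$ at $\p\Omega'$, while $u_\infty$ is locally Lipschitz in $\Omega$. So $\Omega'$ has no boundary point in $\Omega$, and $\Omega'=\Omega$. \qed

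\subsection{Uniqueness of the limit}

\noindent{\bf Proof of (5).} We have just seen that every limit of a flow on $\Omega$ is, up to an affine function, a limit in the sense of Proposition \ref{prop_piece}. If $\Omega$ is uniformly stable, the bound $\mc L_B(u(t))\leq C$ and Fatou's lemma show that every such limit is integrable. Lemma \ref{lem_unique} then gives uniqueness.

Suppose next that the thin set has measure zero. Fix a convergent sequence $u_\epsilon$ as in \S\ref{s_semi}, with $K=B$. Let $u_*$ be its limit, defined on each cell up to an affine function. It has been chosen without reference to the flow. Let $u_\infty$ be the limit, on all the cells, of a flow along a sequence $t_k\to\infty$. By \eqref{eq_ineq}, \eqref{eq_EL} and Fatou's lemma, both $H=H_{u_*}$ and $H=H_{u_\infty}$ satisfy
$$\int_\Delta H:\nabla^2g\,d\mu\leq\mc L_B(g)\qquad\text{for all }g\in\mc C\cap L^2.$$
Take $g=u_\epsilon$ and $g=u(t_k)$. By Fatou's lemma again and \eqref{eq_tame},
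\begin{equation}\label{eq_last}
\int_\Delta H_{u_\infty}:\nabla^2u_*\,d\mu\leq nV,\qquad\int_\Delta H_{u_*}:\nabla^2u_\infty\,d\mu\leq\liminf_{k\to\infty}\mc L_B(u(t_k)).
\end{equation}
By \eqref{eq_matrix}, the two integrals have sum at least $2nV$. By (3), this applies to a subsequence of any sequence of times tending to infinity. Therefore
$$\liminf_{t\to\infty}\mc L_B(u(t))\geq nV.$$
Then \eqref{eq_psi} gives $\|\psi(t)\|^2=o(t)$. By \eqref{eq_LB} and Proposition \ref{prop_rate}, $\mc L_B(u(t))\leq nV+o(1)$. So the sum of the integrals in \eqref{eq_last} is exactly $2nV$, and $H_{u_\infty}=H_{u_*}$ on every cell.

Finally, suppose that $\mc F_B$ is bounded below. By \eqref{eq_tame},
$$\int_\Delta\log\rho_{u_\epsilon}\,d\mu=\mc F_B(u_\epsilon)-\mc L_B(u_\epsilon)\geq-C.$$
But $\rho_{u_\epsilon}\leq C$ by Lemma \ref{lem_sec}, and $\rho_{u_\epsilon}\to0$ almost everywhere on the thin set by Theorem \ref{thm_cpt}. Hence the thin set has measure zero. This completes the proof of Theorem \ref{thm_main}. \qed

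\end{document}
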